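\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{pro}{Proposition}[section]
\newtheorem{thm}[pro]{Theorem}
\newtheorem{lem}[pro]{Lemma}
\newtheorem{cor}[pro]{Corollary}
\newtheorem{question}[pro]{Question}
\def\C{{\mathbb C}} \def\R{{\mathbb R}} \def\Q{{\mathbb Q}} \def\Z{{\mathbb Z}}
\def\HH{{\mathbb H}} \def\sA{{\cal A}} \def\sB{{\cal B}} \def\sC{{\cal C}}
\def\sL{{\cal L}} \def\tr{\operatorname{tr}} \def\ext{\operatorname{ext}}

\begin{document}
\title{A Length Criterion for Commensurability of Hyperbolic Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
If two closed hyperbolic surfaces are commensurable, then there is an integer $N$ such that $N$ times any geodesic length on either surface is a geodesic length on the other. We prove the converse for every surface with a transcendental trace, and so for all but countably many surfaces. Nothing is assumed about multiplicities or genus. The main step is to show that, in any algebraic family of hyperbolic structures, some linear combination of length functions isolates finitely many closed geodesics.
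\end{abstract}

\section{Introduction}

For a closed orientable hyperbolic surface $X$, let $L(X)$ be the set of lengths of its closed geodesics, primitive or not. Two surfaces are commensurable if they have isometric finite covers. Reid asked whether the length spectrum determines the commensurability class (see \cite{Re2}, \cite{FM}). We study the forms of this question in which multiplicities are forgotten.

\begin{question}\label{q:set}
If $L(X)=L(Y)$, must $X$ and $Y$ be commensurable?
\end{question}

\begin{question}\label{q:rational}
If $\Q\cdot L(X)=\Q\cdot L(Y)$, must $X$ and $Y$ be commensurable?
\end{question}

For arithmetic surfaces both answers are yes (\cite{Re1}, \cite{Re2}). Prasad and Rapinchuk \cite{PR} call the hypothesis of question \ref{q:rational} length-commensurability. They analyze it for arithmetic locally symmetric spaces, and they show that it determines the invariant trace field even without arithmeticity. Wolpert \cite{Wol} proved that a generic surface is determined by its lengths counted with multiplicity. Without multiplicities, the genus is not determined: every surface has pairs of finite covers with equal length sets and arbitrarily large ratio of areas \cite{LMNR}. Also, incommensurable surfaces can share an arbitrarily long initial part of the spectrum \cite{FM}.

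\subsection{Commensurability Results}

Call $X$ \emph{transcendental} if $e^l$ is transcendental for some $l\in L(X)$. Equivalently, some element of its Fuchsian group has transcendental trace. Since finitely many traces determine a surface, only countably many surfaces fail to be transcendental.

\begin{thm}\label{thm:main}
Let $X,Y$ be closed orientable hyperbolic surfaces with $X$ transcendental. The following are equivalent.
\begin{enumerate}
\item $X$ and $Y$ are commensurable.
\item For some integer $N\ge1$, $N\cdot L(X)\subset L(Y)$ and $N\cdot L(Y)\subset L(X)$.
\item For some integer $N\ge1$, $N\cdot L(X)\subset L(Y)\subset\Q\cdot L(X)$.
\end{enumerate}
\end{thm}

\begin{cor}
Outside a countable set of surfaces $X$, every closed orientable hyperbolic surface $Y$, of any genus, with $L(Y)=L(X)$ is commensurable with $X$.
\end{cor}

So for transcendental surfaces, question \ref{q:set} is settled, and question \ref{q:rational} is settled when the denominators are bounded in one direction. We do not treat unbounded denominators, or non-arithmetic surfaces all of whose traces are algebraic.

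\subsection{Isolating Closed Geodesics}

A transcendental trace lets us deform $X$ and $Y$ together while keeping all coincidences of lengths. Let $\Gamma=\pi_1(Y)$. By an \emph{algebraic family} we mean representations $\rho_t:\Gamma\to SL_2(\C)$ depending regularly on a point $t$ of a smooth connected affine curve $V$, together with a local coordinate on $V$, also written $t$, such that
\begin{itemize}
\item $\rho_0$ uniformizes $Y$, and $\rho_t$ is Fuchsian for real $t$ near $0$;
\item for some $\gamma$, the translation length $\ell_t(\gamma)$ of $\rho_t(\gamma)$ has nonzero derivative at $0$.
\end{itemize}
For a finite signed measure $\nu$ on a short real interval about $0$, put
$$\nu(\gamma)=\int\ell_t(\gamma)\,d\nu(t).$$

\begin{thm}\label{thm:isolate}
Given an algebraic family and an interval about $0$, there are a finite signed measure $\nu$ on that interval and a nonempty finite union $\sC\subset T_1(Y)$ of closed orbits such that
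\begin{itemize}
\item $\nu(\gamma)\ge0$ for all closed geodesics $\gamma$, with equality for those in $\sC$;
\item for every neighborhood $O$ of $\sC$ there is a $c>0$ such that $\nu(\gamma)$ is at least $c$ times the time that $\gamma$ spends outside $O$.
\end{itemize}
\end{thm}

Such a $\nu$ recognizes, from lengths alone, the geodesics made of a bounded number of long windings around $\sC$. Their traces determine the pattern formed by the lifts of $\sC$, and this gives theorem \ref{thm:main}.

Theorem \ref{thm:isolate} is a statement in ergodic optimization, and we use the standard notion of an Aubry set (see \cite{Jen}). The usual theorems on periodic optimizers allow arbitrary perturbations of the potential, whereas we have only the functions $\ell_t$. We begin with Thurston's maximally stretched lamination \cite{Thu}, which need not have a closed leaf. We then perturb $\nu$ so that close encounters of two strands are rewarded for crossing instead of penalized, or the reverse. If this never simplified the Aubry set, then certain ratios of lengths would stay in a finite set. An integrality property, which comes from the algebraicity of $V$, rules that out. The passage from a no-crossing condition to low complexity is familiar in ergodic optimization; compare \cite{BR} and \cite{GS}.

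\subsubsection{Organization of Paper}

\begin{itemize}
\item section \ref{sec:comm}: Theorem \ref{thm:main} is deduced from theorem \ref{thm:isolate}.
\item section \ref{sec:costs}: General facts about Aubry sets are proven.
\item section \ref{sec:first}: A first Aubry set is constructed and its integrality is established.
\item section \ref{sec:lower}: Its complexity is lowered to zero, proving theorem \ref{thm:isolate}.
\item section \ref{sec:calc}: The estimates and combinatorial facts used earlier are collected.
\end{itemize}

\section{Notation}\label{sec:notation}

The constants $c,C>0$ and $\theta\in(0,1)$ may change from line to line. Closed geodesics are oriented. Given an algebraic family, fix a coordinate disk $\Omega$ about $0$ on which $\rho_t$ is quasi-Fuchsian. Let $J=[-T,2T]\subset\Omega$ and $I=[T,2T]$, where $T>0$ is small. The functions $\ell_t(\gamma)/\ell_T(\gamma)$ are holomorphic on $\Omega$ with positive real part, so they are uniformly bounded on compact subsets.

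\medskip\noindent{\bf Costs.} A \emph{cost} is a finite signed measure $\nu$ on $J$ with $\inf_\gamma\nu(\gamma)/\ell_T(\gamma)=0$. Any signed measure becomes a cost on adding a suitable multiple of $\delta_T$. The norm $\|\nu\|$ is the total variation. The \emph{Aubry set} $A(\nu)\subset T_1(Y)$ consists of all limits of points on closed geodesics $\gamma_k$ with $\nu(\gamma_k)\to0$. It is closed and flow invariant.

\medskip\noindent{\bf Tracks.} A geodesic lamination has a generic train track which carries every geodesic staying close enough to it in $T_1(Y)$ (see \cite{PH}, \S\S1.5--1.6). Its oriented train paths are the paths of a finite directed graph, with edges labeled by elements of $\Gamma$, such that
\begin{itemize}
\item at most two edges enter, and at most two leave, each vertex;
\item paths are uniform quasigeodesics, and distinct bi-infinite paths give distinct geodesics;
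\item two forward (or backward) rays which diverge at a vertex have distinct endpoints at infinity, in an order determined by the edges at which they diverge.
\end{itemize}
We call such a graph a \emph{track}, and discard edges lying on no closed path. The listed properties persist under passing to subgraphs, to the graphs $G_n$ below, and to subdivisions. A \emph{word} is a finite path $w$, and $|w|$ is its number of edges. A \emph{cycle} is a closed path. We identify it with its periodic extension and with its closed geodesic.

If cycles $a,a'$ are based at the same vertex, their \emph{overlap} is the maximal common subpath $b$ of their periodic extensions around that vertex. Passing from $a,a'$ to $aa'$, or back, is a \emph{reconnection}. Its \emph{energy} is $\nu(aa')-\nu(a)-\nu(a')$. For a cost, $\nu(aa')\ge0$, so
\begin{equation}\label{eq:energy}
\nu(a)+\nu(a')\ge-(\textnormal{energy}).
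\end{equation}
Suppose $b$ can be preceded by edges $u\ne u'$ and followed by edges $v\ne v'$. Of the two \emph{diagonal pairs} $\{ubv,u'bv'\}$ and $\{ubv',u'bv\}$, exactly one consists of strands that cross.

\medskip\noindent{\bf Languages.} A \emph{language} $\sL$ is the set of subwords of a collection of cycles, or a decreasing intersection of such sets. When all closed geodesics of small cost are carried by a track, we identify $A(\nu)$ with its language.

The graph $G_n(\sL)$ has the words of length $n$ as vertices and the words of length $n+1$ as edges. Noninteger $n$ are rounded down. Every edge lies on a cycle. The \emph{core} is the union of the components that are not circles. A word is \emph{left} (\emph{right}) \emph{special} if it has two extensions to the left (right), and \emph{bispecial} if it is both. For bispecial $b$, let $\ext(b)\in\{2,3,4\}$ count the words $ubv\in\sL$. Let $p(n)$ count the words of length $n$. Then $\sigma(n)=p(n+1)-p(n)$ is the number of left special words of length $n$, and also the number of right special ones. By counting extensions \cite{Cas},
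\begin{equation}\label{eq:cassaigne}
\sigma(n+1)-\sigma(n)=\sum_{b\textnormal{ bispecial},\ |b|=n}(\ext(b)-3).
\end{equation}
We call $\sL$ \emph{regular} in a range of lengths if $\ext(b)=3$ for all bispecial $b$ in that range.

\section{Commensurability}\label{sec:comm}

In this section we prove theorem \ref{thm:main}, assuming theorem \ref{thm:isolate}. If there is a common cover of degree at most $d$ over both surfaces, then (2) holds with $N=d!$. Clearly (2) implies (3). So assume (3), and lift the Fuchsian groups $\Gamma_X,\Gamma_Y$ to $SL_2(\R)$.

\begin{lem}\label{lem:deform}
There are algebraic families for $X$ and $Y$, over the same curve, such that the following hold identically in $t$. For each $\gamma\in\Gamma_X$ there is a $w\in\Gamma_Y$ with $\ell_t(w)=N\ell_t(\gamma)$. For each $w\in\Gamma_Y$ there are $\gamma\in\Gamma_X$ and $m\ge1$ with $\ell_t(\gamma)=m\ell_t(w)$.
\end{lem}

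\begin{proof}
Let $Z$ be the smallest subvariety defined over $\Q$, in the product of the two representation varieties, that contains the given pair. The coincidences in (3) are equations $(\tr w)^2=(\tr\gamma^N)^2$ and $(\tr\gamma)^2=(\tr w^m)^2$, so they hold on $Z$. The given pair is a $\Q$-generic point of $Z$. Hence it is a smooth point, and any transcendental trace has nonzero differential there. Cut $Z$ by real hyperplanes to get a curve, smooth at this point, along which that differential is still nonzero. Let $V$ be the normalization of the component through the point. Nearby real points give Fuchsian representations.
\end{proof}

\subsection{Reading a Chain from its Trace}

Let $D(x)=\operatorname{diag}(x,x^{-1})$ and let $A_*$ be its axis. Call a matrix in $SL_2(\R)$ \emph{full} if none of its entries vanishes. The \emph{chain} of $(d_2,\dots,d_{k-1})$ is the sequence of lines $A_*,\ d_2A_*,\ \dots,\ d_2\cdots d_{k-1}A_*$.

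\begin{lem}\label{lem:read}
Let $k\ge4$, let $d_1,\dots,d_k,e_1,\dots,e_l$ be full, and let $y_1,\dots,y_l$ be nonconstant monomials, with real exponents, in $x_1,\dots,x_k$. Suppose that
$$\tr\big(D(y_1)e_1\cdots D(y_l)e_l\big)=\pm\tr\big((D(x_1)d_1\cdots D(x_k)d_k)^N\big)$$
identically. Then the chain of $(d_2,\dots,d_{k-1})$ is congruent, up to reversal, to the chain of $k-2$ cyclically consecutive $e_j$.
\end{lem}

\begin{proof}
By fullness, the Newton polytope of the left side is the sum of the segments $[-r_j,r_j]$, where $r_j$ is the exponent vector of $y_j$. That of the right side is $[-N,N]^k$. So each $y_j$ is a power of one variable $x_i$. Call $i$ its \emph{color} and $|r_j|$ its \emph{weight}. A \emph{block} is a maximal run of factors of one color. An \emph{arc} is the product lying between two successive blocks of the same color.

The leading coefficient in $x_1$ on the right is $\pm P^N$, where
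$$P=(d_1D(x_2)d_2\cdots D(x_k)d_k)_{11}.$$
We claim that every divisor of $P^N$, among polynomials with real exponents, is a monomial times a power of $P$. Grading by the orderable group $(\R/\Q)^{k-1}$ reduces this to the irreducibility of $P$ in each ring $\C[x_2^{\pm1/M},\dots,x_k^{\pm1/M}]$. Write $P=\alpha x_2+\beta x_2^{-1}$. Up to nonzero constants, $\alpha$ and $\beta$ form a column of a matrix of determinant one, so they are coprime. Further, $\beta$ is not a unit, and up to a monomial it has degree one in each of $x_3^2,\dots,x_k^2$. So it is squarefree, and it remains so on any finite cover of the torus. Eisenstein's criterion proves the claim.

The leading coefficient on the left is a constant times the product of one entry from each arc between blocks of color $1$. So each of these entries is a monomial times some $P^m$. Comparing Newton polytopes, the monomial is constant, and every other color has total weight $m\ge1$ in the arc. The same holds with any color in place of $1$. Thus between two successive blocks of one color, every other color occurs. It follows that every other color occurs there in exactly one block.

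Cut an arc after its first block, of color $i$ say. This writes the entry as a sum of two products of a function of $x_i$ and a function of the other variables. But $P=\alpha'x_i+\beta'x_i^{-1}$ with $\alpha'/\beta'$ nonconstant, so $P^m$ needs $m+1$ such products. Hence $m=1$.

Since $k\ge4$, any block $B(x)=D(x^{r})e\cdots e'D(x^{r'})$ is neither first nor last in some arc. The entry of that arc is $uB(x)v$, where the row $u$ and the column $v$ depend on disjoint sets of other variables. The values of $u$ span $\R^2$, as do those of $v$. So all entries of $B(x)$ lie in the span of $x$ and $x^{-1}$. If the block had more than one diagonal factor, one of its entries would have top exponent $1-2|r'|\in(-1,1)$. So every block is $D(x_i^{\pm1})$. Reversing orientations of axes, we may take it to be $D(x_i)$.

Now fix an arc between blocks of color $1$, and compare the coefficients of the monomials $\prod x_i^{\pm1}$ in its entry with those in $P$. Varying the signs of $x_i$ and $x_j$ gives a $2\times2$ array of coefficients. This array has rank two exactly when the two variables are adjacent in the product. So the variables occur in the same order, or in the reverse order. Transposing reverses the chain, so assume the order is the same, and number the $e_j$ to match. The arrays then give $e_i=R_id_iR_i'$ for $2\le i\le k-1$, with $R_i,R_i'$ real and diagonal. Varying a single sign shows that $R'_{i-1}R_i$ is scalar for $3\le i\le k-1$. So $R_2\in PGL_2(\R)=Isom(\HH^2)$ carries one chain to the other.
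\end{proof}

\subsection{Proof of theorem \ref{thm:main}}

We use Laurent's theorem \cite{Lau} in the following form. The zero set of a finite linear combination of characters $\Z^r\to\C^\times$ is a finite union of cosets of subgroups of $\Z^r$.

\begin{proof}(of theorem \ref{thm:main})
Take the families of lemma \ref{lem:deform}, and apply theorem \ref{thm:isolate} to $Y$. Choose $a\in\Gamma_X$ whose length function is a positive multiple of that of an orbit in $\sC$. Then $\nu(a)=0$. At $t=0$, let $\sA$ be the set of $\Gamma_X$-translates of the axis of $a$, and let $\sB$ be the set of lifts of $\sC$. Both sets are locally finite. Distinct lines of the same set share no endpoint.

Claim: every finite subset of $\sA$ is congruent to a subset of $\sB$.

Take $a$ diagonal. Enlarging the subset and translating it, we may suppose that it is the chain of $(d_2,\dots,d_{k-1})$, where $k\ge4$ and the $d_i\in\Gamma_X$ are full. Choose any full $d_1,d_k\in\Gamma_X$, and put $\gamma(n)=a^{n_1}d_1\cdots a^{n_k}d_k$. When all $n_i$ are large, the leading term of the trace gives
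$$\ell_t(\gamma(n))=(n_1+\dots+n_k)\ell_t(a)+O(1)$$
uniformly on $J$, as in \cite[proposition 8.1]{Bow}. So $\nu(\gamma(n))$ is bounded.

The partner $w(n)\in\Gamma_Y$ of $\gamma(n)$ therefore spends a bounded time outside any fixed neighborhood of $\sC$. So it consists of boundedly many windings around orbits of $\sC$, joined by arcs of bounded length. That is, $w(n)$ is conjugate to $c_1^{m_1}e_1\cdots c_l^{m_l}e_l$, where the $c_j$ have axes in $\sB$ and $(c_1,e_1,\dots,c_l,e_l)$ belongs to a finite list.

For each member of the list and each sign, apply Laurent's theorem to
$$\tr(c_1^{m_1}e_1\cdots c_l^{m_l}e_l)=\pm\tr(\gamma(n)^N).$$
We obtain finitely many cosets whose projections to $\Z^k$ cover all $n$ with large coordinates. Cosets of infinite index have density zero, so the projections of finite index cover $\Z^k$. Take one that contains $0$. Then the equation holds for all $n$ in a subgroup of finite index, with $m$ an integral affine function of $n$.

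Diagonalize the $c_j$, let $\lambda$ be the eigenvalue of $a$ of modulus greater than one, and put $x_i=|\lambda|^{n_i}$. By independence of characters, we get an identity of the form in lemma \ref{lem:read}. Absorb constant diagonal factors into the $e_j$. Merge two adjacent diagonal factors whenever the matrix between them preserves $A_*$, and repeat. Because $n=0$ is among our solutions, the chains of the resulting $e_j$ are congruent to sequences of lines of $\sB$. In particular these $e_j$ are full. Lemma \ref{lem:read} proves the claim.

Since $\Gamma_Y\backslash Isom(\HH^2)$ is compact, the closed set $E=\{g:g\sA\subset\sB\}$ is nonempty. It is discrete, because $\sB$ is locally finite and two distinct lines of $\sA$ have finite joint stabilizer. So $\Gamma_Y\backslash E$ is a finite set, on which $\Gamma_X$ acts from the right. For $g\in E$, the group $\Gamma_X\cap g^{-1}\Gamma_Yg$ thus has finite index in $\Gamma_X$, and the surfaces are commensurable.
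\end{proof}

The last step is an elementary case of the principle that exceptional orbits in a product of unit tangent bundles come from commensurations; compare \cite[lemma 3.2]{Bow}.

\section{Costs}\label{sec:costs}

The lengths $\ell_t$, $t\in J$, are the periods of uniformly H\"older functions on $T_1(Y)$. So cutting and rejoining closed geodesics at two points within distance $\epsilon$ changes the total cost by $O(\|\nu\|\epsilon^\alpha)$, for a fixed $\alpha>0$.

\begin{lem}\label{lem:gap}
For any cost $\nu$, the set $A(\nu)$ is nonempty. For each open $O\supset A(\nu)$ there is a $c>0$ such that $\nu(\gamma)$ is at least $c$ times the time that $\gamma$ spends outside $O$.
\end{lem}

\begin{proof}
Suppose $\gamma_k$ spends time $\tau_k$ outside $O$ and $\nu(\gamma_k)/\tau_k\to0$. By the definition of $A(\nu)$, $\tau_k\to\infty$. Given $\epsilon$, there are $q\ge c(\epsilon)\tau_k$ points of $\gamma_k$ outside $O$ which lie in one $\epsilon$-ball and are at least one unit of time apart. Cut at these points and close up the pieces. This gives $q$ closed geodesics of total cost at most $\nu(\gamma_k)+Cq\epsilon^\alpha$. One of them has cost at most $o(1)+C\epsilon^\alpha$, and it passes within $C\epsilon$ of the complement of $O$. So $A(\nu)\not\subset O$, a contradiction. Taking $O=\emptyset$ shows that $A(\nu)\ne\emptyset$.
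\end{proof}

\begin{lem}\label{lem:cheap}
Let $a$ be a cycle in a track. If each of its subwords of length $n+1$ lies on a cycle of cost at most $\eta$, then $\nu(a)\le|a|(\eta+C\|\nu\|\theta^n)$.
\end{lem}

\begin{proof}
Take one such cycle for each of the $|a|$ subwords. By $|a|$ reconnections with overlap of length at least $n$, these become $a$ and a remainder, whose cost is nonnegative. Apply lemma \ref{lem:reconnect}.
\end{proof}

\begin{lem}\label{lem:usc}
Suppose that the closed geodesics of small $\nu$-cost are carried by a track, and that $A(\nu)$ has $p(n)=O(n)$. For each open $O\supset A(\nu)$ there is an $\eta>0$ with the following property. If $\nu'$ is a cost, $\|\nu'-\nu\|<\eta$ and $\nu'(\gamma)<\eta$, then $\gamma\subset O$.
\end{lem}

\begin{proof}
Suppose $\gamma$ passes through $z\notin O$. Fix a large $n$, and let $O_n$ be the $\theta^n$-neighborhood of $A(\nu)$. To each visit of $\gamma$ to $O_n$, assign the vertex of $G_{2n}$ centered at a nearby point of $A(\nu)$. Starting from $z$, take the first visit, and the last visit whose vertex is in the same component. Replace the arc between them by a simple path $\pi$ in $G_{2n}$, and continue from there. There are $O(n)$ components, so there are $O(n)$ replacements.

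Let $\pi'$ be a simple return path for $\pi$. Each replacement amounts to rejoining with the cycle $\pi\pi'$ at two places and discarding a closed geodesic. By lemma \ref{lem:cheap}, the final geodesic $\gamma'$ has
$$\nu'(\gamma')\le Cn^2(\theta^n+\eta).$$
It passes near $z$, so $\nu(\gamma')\ge c$ with $c$ independent of $n$. It spends time at most $C_n$ in the neighborhood of $A(\nu)$ of half the radius of $O_n$. So lemma \ref{lem:gap} gives $\ell_T(\gamma')\le C_n(1+\nu(\gamma'))$. Since $\nu(\gamma')\le\nu'(\gamma')+C\eta\ell_T(\gamma')$, we reach a contradiction by taking $n$ large and then $\eta$ small.
\end{proof}

\begin{lem}\label{lem:round}
Given a cost $\nu$ and $0<r<1$, there are a cost $\nu'$ and a limit $g$ of functions $\ell_t(\gamma)/\ell_T(\gamma)$ such that $\nu'-\nu$ is supported on $I$, $\|\nu'-\nu\|\le Cr$, and for all $\gamma$
$$\nu'(\gamma)\ge r\,\ell_T(\gamma)\int_I\Big(\frac{\ell_t(\gamma)}{\ell_T(\gamma)}-g(t)\Big)^2dt.$$
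\end{lem}

\begin{proof}
The functions $\ell_t(\gamma)/\ell_T(\gamma)$ have compact closure $\cal K$ in $C(J)$. Let $g$ minimize $\nu(h)-r\|h\|^2_{L^2(I)}$ over $h\in\cal K$. Set $\nu'=\nu-2rg\,dt|_I+\beta\delta_T$, with $\beta$ chosen so that $\nu'(g)=0$. Then $\beta=O(r)$, and $\nu'(h)\ge r\|h-g\|_{L^2(I)}^2$ on $\cal K$.
\end{proof}

By the two-constants theorem, on each compact subset of $\Omega$ this gives
\begin{equation}\label{eq:round}
|\ell_t(\gamma)/\ell_T(\gamma)-g(t)|\le C\big(\nu'(\gamma)/r\ell_T(\gamma)\big)^c.
\end{equation}

\section{The First Aubry Set}\label{sec:first}

\subsection{Construction}

Replacing $t$ by $-t$ if necessary, we have $K:=\sup_\gamma\ell_T(\gamma)/\ell_0(\gamma)\ge1+cT$, with $c$ independent of $T$. There is a $K$-Lipschitz map between the two marked surfaces whose local Lipschitz constant is less than $K$ off a geodesic lamination (\cite{Thu}; \cite[theorem 1.3 and corollary 1.12]{GK}). So the Aubry set of the cost $K\delta_0-\delta_T$ is tangent to this lamination. Choose a track for it. Leaves do not cross, so $\ext(b)\le3$ for all $b$, and $p(n)=O(n)$ by (\ref{eq:cassaigne}).

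By lemma \ref{lem:cheap}, for large $n$ all cycles $a$ of $G_n$ have $\ell_T(a)/\ell_0(a)\ge1+cT/2$. The second derivatives of $\ell_t/\ell_0$ are uniformly bounded. So if $T$ was chosen small, then $\frac{d}{dt}\ell_t(a)\ge c\ell_0(a)$ on $J$. Replace the track by this $G_n$. Every word can be closed up by a path of bounded length, so
$$\|\rho_t(b)\|\ge c\,e^{c(t-t')|b|}\|\rho_{t'}(b)\|\qquad(t'<t\textnormal{ in }J).$$

Apply lemma \ref{lem:round} with $r$ small, and call the resulting cost $\nu_0$. By lemma \ref{lem:usc}, its geodesics of small cost are carried by the track. It is the sum of $K\delta_0$ and a measure on $I$. So by lemma \ref{lem:reconnect}, the energy of a reconnection with long overlap $b$ has size comparable to $\|\rho_0(b)\|^{-2}$, and is negative exactly when the strands cross.

By (\ref{eq:energy}), $A_0=A(\nu_0)$ contains no crossing pair with long overlap. Hence $A_0$ is regular beyond some length $n_0$, with $\sigma(n)$ equal to a constant $\sigma_0$. If $\sigma_0=0$, then $A_0$ is a finite union of closed orbits, and theorem \ref{thm:isolate} follows from lemmas \ref{lem:gap} and \ref{lem:cheap}. From now on assume $\sigma_0>0$. By lemma \ref{lem:cheap} and (\ref{eq:round}),
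\begin{equation}\label{eq:flat0}
\ell_t(a)/\ell_T(a)=g(t)+O(\theta^n)\quad\textnormal{for cycles $a$ of }G_n(A_0).
\end{equation}
Here $g'>0$ on $J$.

\subsection{Integrality}

The next proposition is the only step in the proof of theorem \ref{thm:isolate} that uses the whole curve $V$.

\begin{pro}\label{pro:integral}
The track can be replaced by a subdivision of some $G_n(A_0)$ so that, for all $n$ and all cycles $a$ of the new $G_n(A_0)$,
\begin{equation}\label{eq:flat}
\ell_t(a)=f(t)|a|+O(|a|\theta^n)
\end{equation}
on compact subsets of $\Omega$. Here $f$ is a positive multiple of $g$.
\end{pro}

\begin{proof}
Consider the open set of $t\in V$ for which $\rho_t$ is uniformly hyperbolic over $A_0$. Let $U$ be its component containing $\Omega$. Over a compact subset of $U$, uniform hyperbolicity extends to the paths of $G_n(A_0)$ for large $n$. So by the two-constants theorem, $g$ continues to the universal cover of $U$, and (\ref{eq:flat0}) holds on its compact subsets.

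For long words $w\in A_0$, let $L_w(t)=\log\|\rho_t(w)\|/\log\|\rho_T(w)\|$. Let $L$ be the upper semicontinuous regularization of $\limsup_{|w|\to\infty}L_w$. It is subharmonic and nonnegative on $V$, with at most logarithmic growth at the punctures. On $U$ we have $L_w\to\operatorname{Re}g$. So $L$ is harmonic and nonconstant there, and $S=\sup_UL$ is not attained. Choose a point $z\notin U$ of the compactified curve at which $L|_U$ has upper limit $S$, and a local coordinate $\tau$ centered at $z$.

Claim: $U$ contains arbitrarily small circles $|\tau|=r$.

Let $M$ be the supremum of $L$ on the annulus $r/8<|\tau|<8r$. The circle maxima of $L$ are convex in $\log r$, grow at most linearly in $\log(1/r)$, and have a limit in $(0,\infty]$. So all the circle maxima in this annulus are $(1-o(1))M$ as $r\to0$. If $h\le M'$ is subharmonic on $r/4<|\tau|<4r$ and $r/2\le|\tau_0|\le2r$, then the Riesz decomposition and Harnack's inequality give
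\begin{equation}\label{eq:cartan}
\int_{r/2}^{2r}\big(M'-\inf_{|\tau|=r'}h\big)\,dr'\le Cr\big(M'-h(\tau_0)\big).
\end{equation}
Applied to $L$, this yields a circle on which $L\ge(1-o(1))M$. The connected set $U$ meets this circle, at $\tau_0$ say. For all sufficiently long $w$ we then have $L_w(\tau_0)\ge(1-o(1))M$. By Hartogs' lemma, also $L_w\le(1+o(1))M$ on $r/4<|\tau|<4r$.

For large $k$, the graph $G_{2k}(A_0)$ has $O(k)$ edges, and boundedly many branch vertices and components. So boundedly many words of $A_0$, of lengths between $2k$ and $Ck$, contain all its words of length $2k$. By (\ref{eq:cartan}), there is one circle on which $L_w\ge(1-o(1))M$ for all of these words. Submultiplicativity and the upper bound now give $L_w=(1+o(1))M$ on that circle for every word of length $k$ or $2k$.

Thus the matrices $B,B'$ of successive words of length $k$ satisfy $\|B\|\ge e^{cMk}$ and $\|BB'\|\ge e^{-o(1)Mk}\|B\|\|B'\|$. The usual invariant cone argument shows that $\rho_t$ is uniformly hyperbolic over $A_0$ on this circle. The circle meets $U$, so it lies in $U$. This proves the claim.

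If $S$ were finite, the maximum principle would give $L\le S$ near $z$. Then $L$ would extend subharmonically with $L(z)=S$, and would be constant near $z$. This is impossible, so $S=\infty$. By (\ref{eq:cartan}), the circle means of $L$, which are convex in $\log r$, are unbounded. Hence $dg$ has a nonzero period on some circle in $U$.

Let $m(a)$ be the winding number, along this circle, of the large eigenvalue of $\rho_t(a)$. For a suitable orientation and some $\kappa>0$, (\ref{eq:flat0}) gives
$$m(a)=\kappa\,\ell_T(a)(1+O(\theta^n))\quad\textnormal{for cycles $a$ of }G_n(A_0).$$
Fix a large $n$. By lemma \ref{lem:reconnect}, the integer $m$ is additive under reconnections in $G_n(A_0)$. By lemma \ref{lem:graphs}(1), it is the sum of rational weights on the edges. It is positive on every cycle, so after adding a coboundary all weights are positive. Clear denominators, and subdivide each edge according to its weight. The new word length of a cycle is a fixed multiple of $m$, which gives (\ref{eq:flat}).
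\end{proof}

We use this track from now on, and redefine $n_0$ accordingly.

\section{Lowering the Complexity}\label{sec:lower}

In this section all objects depend on a parameter $s$, which ranges over an infinite set of integers chosen in lemma \ref{lem:tame}. Fix a nonprincipal ultrafilter on that set. Assertions are meant for almost all $s$ in the sense of the ultrafilter, and limits are taken along it. Constants do not depend on $s$. A quantity is \emph{small} if it is $O(e^{-cs})$ for some $c>0$.

\subsection{Admissible Costs}

A cost is \emph{admissible} if it has the form
$$\nu=\nu_0+\mu+\sum_{i=1}^k\pm e^{-c_is}\delta_{t_i},$$
where $\mu$ is supported on $I$ and has small norm, the $t_i\in(-T,0)$ are distinct constants, and the $c_i$ are positive constants. Put $t_0=c_0=0$. A \emph{transition} is a number $y>0$ for which $\min_i(c_i+yf(t_i))$ is attained more than once. Let $\sL^R$ be the language of the closed geodesics with $\nu(\gamma)\le e^{-Rs}$, where $R\ge1$. By lemma \ref{lem:usc}, these geodesics are carried by the track, and their subwords of length $n_0+1$ lie in $A_0$.

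\begin{lem}\label{lem:admissible}
For admissible $\nu$ there are $\delta,C>0$ such that, for each $x$ and all sufficiently large $R$:
\begin{enumerate}
\item $G_{\delta s}(\sL^R)\subset G_{\delta s}(A_0)$.
\item Let $b\in\sL^R$ have length in $[n_0,xs]$, at distance more than $C$ from $ys$ for every transition $y$. Then the energy of a reconnection with overlap $b$ has size comparable to $\max_ie^{-c_is-|b|f(t_i)}$, and has the sign of the corresponding term. If $b$ is bispecial, then $\ext(b)\le3$.
\item $\sigma(n)\le C$ for all $n\le xs$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $ubv$ be a shortest word of $\sL^R$ outside $A_0$, and suppose it has length at most $s$. Then $b$ is bispecial in $A_0$, and its other three extensions lie in $A_0$. So $ubv'$ and $u'bv$ do not cross, while $ubv$ and $u'bv'$ do. Take a cycle of cost at most $e^{-s}$ through $ubv$, and a simple cycle of $G_s(A_0)$ through $u'bv'$. The latter has small cost by lemma \ref{lem:cheap}. The energy is at most $-ce^{-C|b|}$ plus a small quantity. So (\ref{eq:energy}) forces $|b|\ge cs$, proving (1).

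By (1) and lemmas \ref{lem:reconnect} and \ref{lem:birkhoff}, the $i$-th term of the energy has size comparable to $e^{-c_is-|b|f(t_i)}$, with constants independent of $x$. Here $\nu_0+\mu$ counts as the term $i=0$. For the lengths in (2), one term dominates. It has opposite signs for the two diagonal pairs. By (\ref{eq:energy}), the pair with negative energy cannot lie in $\sL^R$ when $R$ is large. This proves (2).

By (\ref{eq:cassaigne}), $\sigma$ increases at only boundedly many lengths, and it at most doubles at each. This proves (3).
\end{proof}

Call an admissible cost \emph{tame} if, for some constants $x,R,\epsilon>0$, the graph $G_{xs}(\sL^R)$ has no cycle shorter than $\epsilon s$.

\begin{lem}\label{lem:tame}
For a suitable infinite set of values of $s$, there is a tame cost.
\end{lem}

\begin{proof}
Fix $t_1\in(-T,0)$ and $0<c_1<f(0)-f(t_1)$. Let
$$\nu=\nu_0-e^{-c_1s}\big(\delta_{t_1}-g(t_1)\delta_T\big)+\beta\delta_T,$$
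with $\beta$ chosen to make $\nu$ a cost. On cycles $a$ of $G_{Qs}(A_0)$ we have $\nu(a)=(\beta+O(\theta^{Qs}))\ell_T(a)$. Suppose that $A_0$ has a bispecial word of length $s$. Its noncrossing pair lies in $A_0$ and has energy at most $-e^{-Cs}$. Apply (\ref{eq:energy}) to simple cycles of $G_{Qs}(A_0)$ through this pair. For a large constant $Q$ we get $\beta\ge e^{-2Cs}$, and every cycle of $G_{Qs}(A_0)$ has cost at least $e^{-3Cs}$.

On the other hand, by lemma \ref{lem:cheap}, a cycle of length at most $s$ in $G_{xs}(\sL^R)$ has cost less than $e^{-3Cs}$ if $x$ and $R$ are large. It is also a cycle of $G_{\delta s}(A_0)$. So it suffices to find $\epsilon$, and infinitely many lengths $s$ of bispecial words, such that every cycle of $G_{\delta s}(A_0)$ shorter than $\epsilon s$ survives in $G_{Qs}(A_0)$.

Let $n$ be large. The primitive cycles of length at most $n/2$ in $G_n(A_0)$ are pairwise disjoint, by the Fine--Wilf periodicity lemma. Those that do not survive at all levels lie in the core, so each contains a left special vertex. Hence they disappear at no more than $\sigma_0$ different levels. By lemma \ref{lem:graphs}(3), every interval $[m,Cm]$ with $m$ large contains the length of a bispecial word. So for a large constant $\Lambda$, there is such a length $s$ for which $[\delta s-1,Qs+1]$ lies in $[n,\Lambda n]$ and avoids those levels. Take $\epsilon=1/(2\Lambda)$.
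\end{proof}

Let $\nu$ be tame and $x$ large. The graph $G_{xs}(\sL^R)$ has $O(s)$ edges, boundedly many branch vertices and no cycle shorter than $\epsilon s$. So it has boundedly many subgraphs that are unions of cycles, and it is independent of $R$ for large $R$. For $n=O(s)$ we denote the stable graph by $G_n(\nu)$, and we speak of the \emph{words of $\nu$}. Beyond the last transition, $\sigma(xs)$ is nonincreasing in $x$. Let $\sigma(\nu)$ be its eventual value.

A \emph{deep cycle} of $\nu$ is a cycle of length $O(s)$ in $G_{Qs}(\nu)$, where the constant $Q$ is chosen last, as large as the argument requires. Its cost is $O(s\theta^{Qs})$ by lemma \ref{lem:cheap}. Every word of $\nu$ lies on a deep cycle.

\begin{lem}\label{lem:stable}
Given a tame $\nu$ and a large $x$, there is an $R$ such that every admissible $\nu'$ with $\|\nu'-\nu\|\le e^{-Rs}$ is tame and has $G_{xs}(\nu')\subset G_{xs}(\nu)$.
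\end{lem}

\begin{proof}
Choose $R$ with $G_{xs}(\nu)=G_{xs}(\sL^{R-1})$. By lemmas \ref{lem:admissible}(3) and \ref{lem:cheap}, a word of length $xs+1$ on a geodesic of sufficiently small $\nu'$-cost also lies on a cycle of length $O(s)$ and $\nu'$-cost at most $e^{-Rs}$. The $\nu$-cost of this cycle is $O(se^{-Rs})$.
\end{proof}

\subsection{A Cost of Least Complexity}

Choose a tame $\nu$ for which $\sigma=\sigma(\nu)$ is least. We will show that $\sigma=0$, so suppose that $\sigma>0$. Fix $x_0$ beyond all transitions, so large that $\nu$ is regular from length $x_0s$ on and $G_{x_0s}(\nu)$ has no cycle shorter than $\epsilon s$. We take $\epsilon<\min(\delta,x_0)$.

Suppose $\nu'$ is tame, $G_{x_0s}(\nu')\subset G_{x_0s}(\nu)$, and its bispecial words of length at least $x_0s$ have $\ext\le3$. By (\ref{eq:cassaigne}) and the minimality of $\sigma$, such a $\nu'$ is also regular from $x_0s$ on, with the same $\sigma$. Call it \emph{good} if, in addition, it is an output of lemma \ref{lem:round} with $r=e^{-Rs}$ for some constant $R$. Write $g_{\nu'}$ for the corresponding function, and put
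$$D^{\nu'}_t(a)=\ell_t(a)-g_{\nu'}(t)\ell_T(a).$$
By (\ref{eq:round}), on deep cycles of $\nu'$ this is smaller than any prescribed $e^{-Cs}$. By lemmas \ref{lem:round}, \ref{lem:admissible} and \ref{lem:stable}, we may assume that $\nu$ itself is good.

Let $t_*$ be the least of the $t_i$, and let $\pm e^{-c_*s}$ be its coefficient. This term dominates beyond $x_0s$. Fix $t'\in(-T,t_*)$, and a small disk $\Delta$ about $t'$ on which $c<\operatorname{Re}f<f(T)-c$.

\begin{lem}\label{lem:expand}
There are an integer $q$ and a finite set $H$ of uniformly bounded holomorphic functions on $\Delta$ (depending on $s$) with the following property. Let $\nu'$ be good, let $x_0s\le n=O(s)$, and let $a$ be a cycle of length $O(s)$ in $G_n(\nu')$. Then $e^{nf}D^{\nu'}(a)$ is bounded on $\Delta$. If $a$ is simple, then up to a small error it is a sum of at most $q$ terms $\pm e^{-jf}h$, with integers $j\ge0$ and $h\in H$. Neither $q$ nor $H$ depends on $n$ or $\nu'$.
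\end{lem}

\begin{proof}
A path shorter than $\epsilon s$ in $G_n(\nu')$ repeats no vertex. So at most $2^\sigma$ such paths of a given length start, or end, at a given vertex. Hence the number of bispecial words with lengths in $[n,n+\epsilon s/2]$ is bounded in terms of $\sigma$. So is the number of visits that a simple cycle of $G_{n+\epsilon s/2}(\nu')$ makes to branch vertices of $G_n(\nu')$.

Let $a$ be simple. By lemma \ref{lem:graphs}(2), its homology class is an integer combination of simple cycles of $G_{n+\epsilon s/2}(\nu')$, of size bounded in terms of $\sigma$. By lemma \ref{lem:graphs}(1), $\ell_t(a)$ is the same combination of their lengths, plus the effect of at most $q=q(\sigma)$ reconnections with overlap of length at least $n$.

Repeat this until the cycles are deep. That takes boundedly many further reconnections, with overlaps of length at least $n+\epsilon s/2-1$. By lemmas \ref{lem:reconnect} and \ref{lem:birkhoff}, their effects are small compared with $e^{-nf(t)}$. So are all the effects on $\ell_T$, and the values of $D^{\nu'}$ on deep cycles.

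It remains to describe one of the first $q$ reconnections. All cycles involved have length at least $\epsilon s$. By the same two lemmas, its effect is $\pm e^{-|b|f}(h+\textnormal{small})$. Here $h$ is bounded, and depends only on the parts of the two strands within $\epsilon s/4$ of the two ends of $b$. These parts are determined by paths of length $\epsilon s/4$ in $G_{x_0s}(\nu)$ that end at a left special vertex or start at a right special vertex. There are boundedly many such paths, and this gives $H$.

A general $a$ splits into boundedly many simple cycles by reconnections in $G_n(\nu')$. This gives the bound.
\end{proof}

\begin{lem}\label{lem:flip}
For every $x$ there are $n$, with $xs\le n=O(s)$, and a good $\nu'$ such that $G_n(\nu)$ and $G_n(\nu')$ have the same core and
$$|g_{\nu'}(t')-g_\nu(t')|\ge c\,e^{-nf(t')}/s.$$
\end{lem}

\begin{proof}
Consider the words $b$ spelled by paths of $G_{x_0s}(\nu)$ from a left special vertex to a right special vertex. The limits of $|b|/s$ form a locally finite set. Choose a large $y$ outside it. Let $n$ be the length of the shortest bispecial word of $\nu$ longer than $ys$. Then $(y+c)s\le n=O(s)$ by lemma \ref{lem:graphs}(3). Put
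$$\eta=e^{-c_*s-ys(f(t_*)-f(t'))},\qquad\psi=\delta_{t'}-g_\nu(t')\delta_T.$$
Form the cost $\nu\mp\eta\psi+\beta\delta_T$, with the sign opposite to that of the term $t_*$. Apply lemma \ref{lem:round} to it with $r=e^{-Rs}$, and call the result $\nu'$. We take $R$ so large, in terms of $y$, that this last change is negligible below.

The only new transition is $y$. Before $ys$ the energies of $\nu$ and $\nu'$ have the same signs, and after $ys$ they have opposite signs. By lemmas \ref{lem:stable} and \ref{lem:admissible} and the choice of $y$, the cost $\nu'$ is good. Up to negligible errors,
\begin{eqnarray}
\nu'(a)&=&\beta\ell_T(a)\quad\textnormal{for deep cycles $a$ of $\nu$},\label{eq:old}\\
\eta|D^\nu_{t'}(a)|&\ge&\beta\ell_T(a)\quad\textnormal{for deep cycles $a$ of $\nu'$}.\label{eq:new}
\end{eqnarray}
The second line holds because $\nu(a)\ge0$ and $\psi(a)=D^\nu_{t'}(a)$.

Suppose $ubv$ is a shortest word of $\nu'$ that is not a word of $\nu$, and that $|b|<n$. Then $b$ is bispecial for $\nu$, so $x_0s-1\le|b|\le(y-c)s$. The pair $\{ubv',u'bv\}$ belongs to $\nu$, so its energy is positive. Hence $\{ubv,u'bv'\}$ has $\nu'$-energy at most $-cE$, where $E=e^{-c_*s-|b|f(t_*)}$.

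Take a deep cycle $a$ of $\nu'$ through $ubv$, and a deep cycle of $\nu$ through $u'bv'$. By (\ref{eq:energy}) and (\ref{eq:old}), $\beta\ge cE/s$. But $a$ is a cycle of $G_{|b|}(\nu)$. So (\ref{eq:new}) and lemma \ref{lem:expand} give
$$\beta\le C\eta e^{-|b|f(t')}\le Ce^{-cs}E,$$
a contradiction. Therefore $G_n(\nu')\subset G_n(\nu)$. Both graphs have $\sigma$ left special vertices, so their cores are equal.

Finally, take a bispecial word of $\nu$ of length $n$. Its diagonal pair in $\nu$ has $\nu'$-energy at most $-c\eta e^{-nf(t')}$. By (\ref{eq:energy}) and (\ref{eq:old}), $\beta\ge c\eta e^{-nf(t')}/s$. On a deep cycle $a$ of $\nu'$, the quantity $D^\nu_{t'}(a)$ equals $(g_{\nu'}(t')-g_\nu(t'))\ell_T(a)$ up to a negligible error. Now apply (\ref{eq:new}).
\end{proof}

\subsection{Proof of theorem \ref{thm:isolate}}

\begin{proof}(of theorem \ref{thm:isolate})
Consider the ring of families of holomorphic functions on $\Delta$ that are bounded by $e^{o(s)}$ on each compact subset. Those that are small on each compact subset form an ideal. This ideal is prime. Indeed, if a product is small, then one factor is small on at least half of a fixed segment, and the two-constants theorem applies.

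Let $F$ be the fraction field of the quotient, and let $F_0$ be the subfield of families of constants. The functions $e^{-jf}$, with integer $j=o(s)$, form a subgroup $\cal E$ of $F^\times$. They are linearly independent over $F_0$, being eigenvectors of $d/df$ with distinct eigenvalues. So the least exponent $j$ defines a valuation on $F_0[{\cal E}]$. Extend it to a valuation of $F$, with maximal ideal $\mathfrak m$. Then $F_0^\times$ injects into
$$W=F^\times/{\cal E}(1+\mathfrak m).$$

Claim: given $q$ and a finite set $H\subset F$, the nonzero sums of at most $q$ elements of $\pm{\cal E}H$ have finitely many images in $W$.

If one term has strictly least valuation, then the image is that of an element of $\pm H$. Otherwise two nonzero terms $\pm e^{-jf}h$ and $\pm e^{-j'f}h'$ have equal valuation. Then $h$ and $h'$ determine $j-j'$. So the two terms can be combined into one, after enlarging $H$ by a finite set. The claim follows by induction on $q$.

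Take $n$ and $\nu'$ from lemma \ref{lem:flip}. For each simple cycle $a$ in the common core, put
$$E_a=e^{nf}\big(D^\nu(a)-D^{\nu'}(a)\big)=\ell_T(a)\,e^{nf}(g_{\nu'}-g_\nu).$$
This is nonzero in $F$ by lemma \ref{lem:flip}. By lemma \ref{lem:expand}, it is a sum of at most $2q$ elements of $\pm{\cal E}H$, since terms with $\lim j/s>0$ are small. By (\ref{eq:flat}),
$$E_{a'}/E_a=\ell_T(a')/\ell_T(a)=|a'|/|a|\quad\textnormal{in }F_0.$$
By the claim, these ratios lie in one finite subset of $F_0$ for all the levels $n$ that lemma \ref{lem:flip} provides. Two ratios of integers of size $O(s)$ that differ by a small amount are equal. So there are levels $n<n'$, with $n'/n$ as large as we please, at which the sets of lengths of simple cycles in the core are proportional.

These two sets have the same greatest common divisor. Indeed, simple cycles generate the homology of the core, and lemma \ref{lem:graphs}(2) identifies the two homology groups preserving length. So the sets are equal. But the core at level $n'$ has at least $n'-n$ edges and is covered by a number of simple cycles bounded in terms of $\sigma$. Meanwhile, every simple cycle at level $n$ has length at most $Cn$. This is a contradiction.

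Hence $\sigma=0$. For almost every $s$, the graph $G_{x_0s}(\nu)$ is a disjoint union of circles, so $\sC=A(\nu)$ is a finite union of closed orbits. Fix one such $s$. Lemma \ref{lem:cheap} shows that $\nu$ vanishes on $\sC$, and lemma \ref{lem:gap} gives the remaining assertions.
\end{proof}

\section{Calculations}\label{sec:calc}

\subsection{Reconnection}

Over a disk of parameters where $\rho_t$ is uniformly hyperbolic, the expanding and contracting lines of a bi-infinite path $\omega$ are spanned by vectors $\xi_t^\pm(\omega)$ with $\det(\xi^+,\xi^-)=1$. These can be chosen holomorphic in $t$ and H\"older in $\omega$. The first line depends only on the future, and the second only on the past. Write $\omega^j$ for $\omega$ shifted by $j$. The matrix of the first edge takes $\xi^\pm(\omega^1)$ to $e^{\pm\phi_t(\omega)/2}\xi^\pm(\omega)$, up to a common sign.

Let $S_j\phi_t(\omega)=\sum_{0\le i<j}\phi_t(\omega^i)$. Over one period of a cycle $a$, this sum is $\ell_t(a)$. Over any word $w$, its real part is $2\log\|\rho_t(w)\|+O(1)$. The next lemma is a form of the length formula for the orbit pairs of Sieber and Richter \cite{SR}.

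\begin{lem}\label{lem:reconnect}
Let $a,a'$ have a sufficiently long finite overlap $b$, of length $j$. Let $\omega,\omega'$ be their periodic extensions, with time zero at the start of $b$. Uniformly on compact sets of parameters as above,
$$\ell_t(aa')-\ell_t(a)-\ell_t(a')=2\chi\,\frac{(1-e^{-\ell_t(a)})(1-e^{-\ell_t(a')})}{1-e^{-\ell_t(a)-\ell_t(a')}}\,(1+O(\theta^j)),$$
where
$$\chi=\pm e^{-(S_j\phi_t(\omega)+S_j\phi_t(\omega'))/2}\det\big(\xi^-(\omega),\xi^-(\omega')\big)\det\big(\xi^+(\omega^j),\xi^+(\omega'^j)\big).$$
In particular the left side is $O(\|\rho_t(b)\|^{-2})$. For $t\in J$ its size is comparable to $\|\rho_t(b)\|^{-2}$, and it is negative exactly when the strands cross. If the overlap is infinite, it is zero.
\end{lem}

\begin{proof}
Let $\lambda,\lambda'$ be the large eigenvalues. Up to sign, write the matrices as $D(\lambda)$ and $PD(\lambda')P^{-1}$ with $\det P=1$. The trace of their product is
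$$\lambda\lambda'+(\lambda\lambda')^{-1}+\chi(\lambda-\lambda^{-1})(\lambda'-\lambda'^{-1}),$$
where
$$\chi=P_{12}P_{21}=-\det\big(\xi^+(\omega),\xi^+(\omega')\big)\det\big(\xi^-(\omega),\xi^-(\omega')\big).$$
Transporting the first determinant to the other end of $b$ gives the stated formula for $\chi$. Solving for the eigenvalue gives the first formula. For real $t$, the two determinants in the statement are bounded away from zero, by compactness and the last property of a track. Finally, $P_{12}P_{21}\in(-1,0)$ exactly when the axes cross.
\end{proof}

\begin{lem}\label{lem:birkhoff}
Assume (\ref{eq:flat}), and let $t$ lie in a compact subset of $\Omega$. Let $\omega$ be a bi-infinite path in $G_n(A_0)$, and let $j\le n^2$. Then $S_j\phi_t(\omega)-jf(t)$ is bounded independently of $n$. For $m\le n/2$, it is determined up to $O(n^2\theta^m)$ by the parts of $\omega$ within $m$ of the times $0$ and $j$.
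\end{lem}

\begin{proof}
Let $B(n)$ be the supremum of the modulus of this quantity. There is a cycle of $G_n(A_0)$, of length at most $j+Cn$, that agrees with $\omega$ on $[-n,j+n]$. By (\ref{eq:flat}), the sum of $\phi_t-f(t)$ around it is $O(n^2\theta^n)$. The part outside $[0,j]$ has length at most $Cn$. So
$$B(n)\le B(\lceil\sqrt{Cn}\rceil)+O(n^2\theta^n),$$
and $B$ is bounded. Two segments with the same parts near their ends can be closed up by the same path of $G_{2m}(A_0)$. Applying (\ref{eq:flat}) to both gives the last assertion.
\end{proof}

\subsection{The Graphs $G_n$}

\begin{lem}\label{lem:graphs}
Let $\sL$ be a language in a track.
\begin{enumerate}
\item Two collections of cycles of $G_n$ with the same homology class differ by reconnections with overlap of length at least $n$. Apart from those with infinite overlap, the number needed is at most the number of visits to branch vertices.
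\item If $\sL$ is regular at length $n$, then the natural map $H_1(G_{n+1};\Z)\to H_1(G_n;\Z)$ is an isomorphism. It respects cores and preserves length. Its inverse at most doubles the largest edge coefficient, and does not increase it if no word of length $n$ is bispecial.
\item If $\sigma(n)>0$, then there is a bispecial word with length in $[n,n+p(n)]$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), the two collections use each unbranched segment equally often. They differ in how they match incoming with outgoing strands at the branch vertices. A transposition of the matching is a reconnection.

For (2), a class in $G_n$ assigns integers $k(ub)$ and $k(bv)$ to the edges entering and leaving each vertex $b$, with equal totals. A lift assigns integers $k(ubv)$ with these row and column sums. Regularity says that the bipartite graph of extensions of each $b$ is a tree, so there is exactly one lift. Each new coefficient is an old one, or, at a bispecial word, a difference of two old ones. The sum of the coefficients, which is the length, is unchanged.

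For (3), a shortest path in $G_n$ from a left special vertex to a right special vertex spells a bispecial word.
\end{proof}

\end{document}
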